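\documentclass[aps,prx,preprint,amsmath,amssymb]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Fast equilibration of spherical spin glasses above the dynamical temperature:
\texorpdfstring{\\[2mm]\large}{} A logarithmic Sobolev inequality up to the shattering threshold}
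\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent
The Langevin dynamics of a spherical spin glass is predicted to relax quickly at every temperature above the dynamical, or {\it shattering}, temperature $T_d$, even where rare metastable states make the spectral gap exponentially small. Functional inequalities have so far been proved only above a higher temperature $T_{\rm SL}$, at which stochastic localization breaks down. For every finite mixture of $p$-spin interactions with $p\ge3$ and every $T>T_d$, we prove a logarithmic Sobolev inequality with a constant independent of the size $N$, up to an explicit set of exponentially small Gibbs measure. The proof combines Bochner's method with vector fields built from a message-passing iteration: the flow of one field makes the curvature positive on the typical configurations, and the divergence of the others compensates for its failure elsewhere. As a result the dynamics mixes in time $O(\ln N)$ from almost every configuration, in the sense of the Gibbs measure, and from every exponentially warm start. Trial functions show that the threshold $T_d$ is exact. For the pure models we also prove mixing in time $O(\ln N)$ from a uniformly random configuration, without annealing, but only for $T>T_{\rm SL}$.
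\end{abstract}

\maketitle

\section{Introduction}

A liquid can stop flowing without any singularity in its free energy. The spherical $p$-spin model is the standard mean-field description of this fact. Kirkpatrick and Thirumalai \cite{KT} and Crisanti, Horner and Sommers \cite{CHS} predicted that the relaxation time of such models is finite above a temperature $T_d$ and diverges there, while the free energy stays analytic down to a lower temperature. Below $T_d$ the Gibbs measure should shatter into many pieces and the dynamics should age \cite{CK}.

This prediction cannot refer to the spectral gap. Metastable states of exponentially small weight survive up to a temperature larger than $T_d$ \cite{BBM}, and Ben Arous and Jagannath \cite{BAJ} proved, for $p\ge4$, that they make the gap exponentially small. The question is whether, for all $T>T_d$, the rest of the Gibbs measure is free of bottlenecks.

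It has been answered only at higher temperatures. Gheissari and Jagannath \cite{GJ} proved a logarithmic Sobolev inequality at sufficiently high temperature. Huang, Montanari and Pham \cite{HMP} sampled the Gibbs measure by stochastic localization above a temperature $T_{\rm SL}>T_d$, and showed that their method cannot go further. In the same range, Huang, Mohanty, Rajaraman and Wu \cite{HMRW} proved a weak Poincar\'e inequality and analysed simulated annealing. The interval between $T_d$ and $T_{\rm SL}$ is still described as open in \cite{DHMR}. The limiting equations for correlation and response are rigorous \cite{BDG,DGM}, but they describe a few observables at bounded times and do not give mixing. On the other side of the transition, shattering is proved for large $p$ in \cite{AMS}. For the Sherrington--Kirkpatrick model, which is not expected to have a shattered phase, a spectral gap in the whole high-temperature phase was recently obtained in \cite{OAI}.

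In this paper we reach $T_d$. We take our strategy from the work of Arezzo and Scardicchio \cite{AS} on the microcanonical surface of the discrete nonlinear Schr\"odinger equation. They apply Bochner's method where the geometry permits it, pay for the term of the wrong sign with the quantity $\dv X-|X|^2$ of a suitable vector field $X$, and transport the resulting inequality. We use the same three operations. Here the wrong sign comes from the Hessian of a random polynomial instead of a concave boundary, and since we want to control entropy we complete the square on the function itself instead of its gradient. Most of the work lies in constructing the fields.

They come from Bolthausen's iteration \cite{Bolt} for the Thouless--Anderson--Palmer (TAP) equations \cite{TAP}, started at the configuration itself, as in the reconstruction problem on trees \cite{MM}. Integration by parts was used to derive TAP equations in \cite{Chat}, and laws of small Fisher information were studied in \cite{LMRRW}; to our recollection, an iteration started at the spin configuration and tested by integration by parts also appears in \cite{OAI}. Our transport is Moser's flow \cite{Moser}, in the approximate form used for random matrices \cite{GS,BFG}. The new point is that, for $T>T_d$, the iteration expresses the energy as the divergence of a field whose derivatives are bounded independently of $N$ and of the required accuracy.

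Section~\ref{sec:model} states the results. Section~\ref{sec:geometry} collects the facts about the landscape and the iteration. Section~\ref{sec:upper} shows with trial functions that $T_d$ cannot be passed. The inequality is proved in Sections~\ref{sec:lower} and~\ref{sec:steps}, and the mixing times in Section~\ref{sec:completion}. Three computations are deferred to the Appendices.

\section{The model and the results}\label{sec:model}

Let $S$ be the unit sphere of $\R^N$ and $\sigma$ its uniform probability measure. The Hamiltonian is
\[
H=\sum_{p=3}^{p_*}H_p,\qquad H_p(x)=\frac{\gamma_p}{\sqrt N}\sum_{i_1,\dots,i_p=1}^Ng_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},
\]
with independent standard Gaussian couplings $g$. Thus $\E H(x)H(y)=\xi(x\cdot y)/N$, where $\xi(q)=\sum_p\gamma_p^2q^p\not\equiv0$. The temperature is absorbed in $\xi$, and the {\it pure} model is $\xi(q)=\beta^2q^p$. The Gibbs measure, the generator and the Dirichlet form are
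\[
d\mu=Z^{-1}e^{NH}d\sigma,\qquad \mathcal L=\frac1N\Delta_S+\nabla_SH\cdot\nabla_S,\qquad \cE(f)=\frac1N\int|\nabla_Sf|^2d\mu .
\]
This is the usual Langevin dynamics on the sphere of radius $\sqrt N$, with lengths rescaled and time unchanged. We write $\nu_t$ for its law at time $t$, and
\[
\KL(\nu)=\int\ln\frac{d\nu}{d\mu}\,d\nu,\qquad \cI(\nu)=\frac1N\int\Big|\nabla_S\ln\frac{d\nu}{d\mu}\Big|^2d\nu,
\]
so that $\frac{d}{dt}\KL(\nu_t)=-\cI(\nu_t)$. If $d\nu=f^2d\mu$, then $\KL(\nu)=\Ent_\mu(f^2)$ and $\cI(\nu)=4\cE(f)$.

Three conditions, each required for all $q\in(0,1)$, describe the high-temperature phases:
\begin{align}
(1-q)^2\xi''(q)&<1,\tag{SL}\label{SL}\\
\xi'(q)&<q/(1-q),\tag{NS}\label{NS}\\
\xi(q)+q+\ln(1-q)&\le0.\tag{RS}\label{RS}
\end{align}
Each implies the next by integration. The first is the hypothesis of \cite{HMP,HMRW}, who also allow a quadratic interaction. The second, {\it non-shattering}, is the condition $T>T_d$. The third is replica symmetry. For the pure model the first two read $\beta<\beta_{\rm SL}$ and $\beta<\beta_d$, with
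\[
\beta_{\rm SL}^2=\frac{p^{p-1}}{4(p-1)(p-2)^{p-2}},\qquad \beta_d^2=\frac{(p-1)^{p-1}}{p\,(p-2)^{p-2}},
\]
and \eqref{RS} holds up to a value strictly larger than $\beta_d$.

The configurations to be discarded are identified by one number, the Lagrange multiplier of the spherical constraint:
\begin{equation}\label{eq:A}
\lambda(x)=1+x\cdot\nabla H(x),\qquad \lambda^*=1+\xi'(1),\qquad A=\{x\in S:\ \lambda(x)\ge\lambda^*+\eta\}.
\end{equation}
For the pure model $A=\{H\ge\beta^2+\eta/p\}$ consists of the points that lie deeper in the landscape than the equilibrium level $\beta^2$ by a fixed amount.

\begin{theorem}[logarithmic Sobolev inequality]\label{thm:lsi}
Assume \eqref{NS}. There are $\eta,c,C>0$, depending only on $\xi$, such that with probability tending to one $\mu(A)\le e^{-cN}$ and, for all $f\in H^1(S)$,
\begin{equation}\label{eq:lsi}
\Ent_\mu(f^2)\ \le\ C\,\cE(f)+CN\int_Af^2d\mu+e^{-cN}\int f^2d\mu .
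\end{equation}
\end{theorem}

\begin{corollary}[relaxation time]\label{cor:gap}
Assume \eqref{NS}. There are $c,C>0$ such that, with probability tending to one,
\begin{equation}\label{eq:wp}
\Var_\mu f\le C\,\cE(f)+e^{-cN}\|f\|_\infty^2\qquad\text{for all smooth }f,
\end{equation}
and the first Dirichlet eigenvalue of $-\mathcal L$ on $S\setminus A$ is at most $e^{-cN}$, while the second is at least $c$.
\end{corollary}

\begin{theorem}[the threshold is exact]\label{thm:sharp}
Suppose that \eqref{RS} holds and \eqref{NS} does not. For every $c,C>0$, the probability that \eqref{eq:wp} holds tends to zero.
\end{theorem}

\begin{theorem}[mixing]\label{thm:mix}
Assume \eqref{NS}. There are $c,C>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With probability tending to one, the bound
\[
\KL(\nu_t)\le CNe^{-t/C}+e^{-cN},\qquad t\ge1,
\]
holds for every starting point outside a set of Gibbs measure at most $e^{-cN}$, and for every initial law with $d\nu_0/d\mu\le e^{cN}$.
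\item For the pure model with $\beta<\beta_{\rm SL}$, let $\nu_0$ be a deterministic point mass, or $\nu_0=\sigma$. Then $\|\nu_{C\ln N}-\mu\|_{\rm TV}\to0$ in probability.
\end{enumerate}
\end{theorem}

Part (ii) is expected to hold up to $\beta_d$, and we do not prove this. It covers a fraction $\beta_{\rm SL}/\beta_d>\sqrt e/2$ of the predicted interval, including temperatures at which the spectral gap is exponentially small. Remark~\ref{rem:left} isolates what is missing.

\section{Geometry of the landscape}\label{sec:geometry}

\subsection{Traces and divergences}

We write $\nabla$ and $D$ for derivatives in $\R^N$, $P=I-xx^T$ for the projection on the tangent space of $S$, and $\tau=N^{-1}\operatorname{Tr}$. Derivatives of every order are measured in the operator norm of multilinear maps. Polynomials are extended to $\CC^N$, where $x\cdot y$ is bilinear and $|x|$ is the Hermitian norm.

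\begin{lemma}[traces]\label{lem:trace}
There are $C_0=C_0(\xi)$ and events $\mathcal G_N$, of probability tending to one, on which $\|D^pH_p\|\le C_0$ for all $p$ and, for every fixed $n$ and $R$,
\begin{equation}\label{eq:wick}
\tau\big(\nabla^2H(y_1)\cdots\nabla^2H(y_n)\big)=\sum_{\pi}\prod_{\{i,j\}\in\pi}\xi''(y_i\cdot y_j)+o(1).
\end{equation}
The sum is over the non-crossing pairings of $\{1,\dots,n\}$. The error and its derivatives in the $y_i$ tend to zero uniformly over $\mathcal G_N$ and over $y_i\in\CC^N$ with $|y_i|\le R$.
\end{lemma}
The proof is in Appendix~\ref{app:trace}. From now on the disorder lies in $\mathcal G_N$, $N$ is large, and constants depend neither on $N$ nor on the disorder.

\begin{lemma}[equilibrium values]\label{lem:eq}
Assume \eqref{RS}. For every $\theta>0$ there is $c>0$ such that, with probability tending to one, $\mu(|\lambda-\lambda^*|+|H-\xi(1)|\ge\theta)\le e^{-cN}$.
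\end{lemma}
\begin{proof}
Under \eqref{RS}, $N^{-1}\ln Z\to\xi(1)/2$ in probability \cite{Tal,Chen}. For fixed $x\in S$, tilt the law of the disorder by $e^{NH(x)-N\xi(1)/2}$. Then $(\lambda(x),H(x))$ is Gaussian with mean $(\lambda^*,\xi(1))$ and variance $O(1/N)$. So the integral of $e^{NH}d\sigma$ over the set in question has expectation at most $e^{N\xi(1)/2-3cN}$, and Markov's inequality concludes.
\end{proof}

For a tangent field $Y$ let $\dv_\mu Y=\dv_SY+N\nabla_SH\cdot Y$. For a field $\Phi$ on $\R^N$ put
\[
\delta\Phi=s\cdot\Phi-\tau(D\Phi),\qquad s(x)=\lambda(x)\,x-\nabla H(x).
\]
Since $\dv_S(P\Phi)=\operatorname{Tr}(P\,D\Phi)-(N-1)\,x\cdot\Phi$, we have, on $S$ and for any scalar function $\psi$ respectively,
\begin{equation}\label{eq:div}
\tfrac1N\dv_\mu(P\Phi)=-\delta\Phi+\tfrac1N\big(x\cdot\Phi-x\cdot D\Phi\,x\big),\qquad
\delta(\psi\Phi)=\psi\,\delta\Phi-\tfrac1N\nabla\psi\cdot\Phi .
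\end{equation}
Thus, up to $O(1/N)$, a smooth multiple of a divergence is again a divergence.

Expanding $\int|\nabla_Sf+fX|^2d\mu\ge0$ gives, for every Lipschitz tangent field $X$,
\begin{equation}\label{eq:square}
\int|\nabla_Sf|^2d\mu\ \ge\ \int\big(\dv_\mu X-|X|^2\big)f^2d\mu .
\end{equation}
This is the weighted scalar form of the inequality behind the criterion of \cite[Sec.~V]{AS}; for gradient fields it is the Lyapunov inequality of \cite{CGWW}. We choose $X$ proportional to a given field times its own divergence.

\begin{lemma}[the cost of a divergence]\label{lem:square}
Let $Y$ be a smooth tangent field and $u=N^{-1}\dv_\mu Y$, with $|Y|\le\Lambda$ and $|\nabla_Su|\le\Lambda$. For $\theta>0$ there are $c,C>0$, depending only on $\Lambda$ and $\theta$, such that for every $\nu$ with smooth positive density:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\int u^2d\nu\le\Lambda^2(\cI(\nu)+2)/N$;
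\item $\mu(|u|\ge\theta)\le e^{-cN}$;
\item $N\nu(|u|\ge\theta)\le C\,\cI(\nu)+C\,\KL(\nu)/N+e^{-cN}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\omega:\R\to\R$ be smooth with $\omega(u)^2\le u\,\omega(u)$, and let $X=N\omega(u)Y/(2\Lambda^2)$. Then
\[
\dv_\mu X-|X|^2\ \ge\ \frac{N^2}{4\Lambda^2}\,\omega(u)^2-\frac N2|\omega'(u)|,
\]
so that \eqref{eq:square} gives
\begin{equation}\label{eq:omega}
N\int\omega(u)^2d\nu\le\Lambda^2\Big(\cI(\nu)+2\int|\omega'(u)|\,d\nu\Big).
\end{equation}
The choice $\omega(u)=u$ is (1).

For (2) take $\nu\propto e^{tNu^2}\mu$, for which $\cI(\nu)\le4t^2\Lambda^2N\int u^2d\nu$. If $0\le t\le t_0=1/(3\Lambda^2)$, (1) gives $\frac d{dt}\ln\int e^{tNu^2}d\mu=N\int u^2d\nu\le4\Lambda^2$. Hence $\int e^{t_0Nu^2}d\mu\le e^{4/3}$.

For (3) let $\omega(u)$ equal $u$ for $|u|\ge\theta$ and vanish for $|u|\le\theta/2$. With $B=\{|u|\ge\theta/2\}$, \eqref{eq:omega} gives $N\nu(|u|\ge\theta)\le C(\cI(\nu)+\nu(B))$. By (2), $\mu(B)\le e^{-2cN}$ for some $c>0$, and the entropy inequality gives $cN\nu(B)\le\KL(\nu)+\ln(1+e^{cN}\mu(B))\le\KL(\nu)+e^{-cN}$.
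\end{proof}

\subsection{An iteration started at the configuration}

A {\it tree field} is a vector field obtained from $x$ by finitely many linear combinations and operations $(\Phi_1,\dots,\Phi_{p-1})\mapsto D^pH_p[\Phi_1,\dots,\Phi_{p-1},\cdot\,]$, according to a rule that does not depend on $N$. A tree field $\Phi$ and the function $\delta\Phi$ are bounded on bounded sets, with all their derivatives.

Given a parameter $\ell$, put $q_0=1$, $\chi_0=0$, $m^0=x$ and, as long as the denominators do not vanish,
\begin{equation}\label{eq:amp}
\begin{gathered}
a_{k+1}=\ell-\xi'(1)+\xi'(q_k),\qquad \chi_{k+1}=1/a_{k+1},\qquad q_{k+1}=1-\chi_{k+1},\\
h^k=\nabla H(m^k)-\chi_k\,\xi''(q_k)\,m^{k-1},\qquad m^{k+1}=\chi_{k+1}h^k .
\end{gathered}
\end{equation}
Terms carrying the factor $\chi_0$ are always absent. For fixed $\ell$ the $m^k$ are tree fields. We write
\[
J_k=Dm^k,\qquad \Delta_k=q_{k-1}-q_k=\chi_k-\chi_{k-1},\qquad \kappa_k=\int_0^1\xi''(q_k+t\Delta_k)\,dt,
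\]
so that, for $k\ge1$,
\begin{equation}\label{eq:scalar}
a_k-a_{k+1}=\kappa_k\Delta_k,\qquad \Delta_{k+1}=\chi_k\chi_{k+1}\kappa_k\Delta_k .
\end{equation}
The iterates should have the scalar products of a reversed martingale. The defects are
\[
z_{ij}=m^i\cdot m^j-q_{\max(i,j)},
\]
and $z_{00}=0$ on $S$. The next Proposition expresses each defect through a divergence and earlier defects, at {\it every} configuration.

\begin{proposition}[the defects are divergences]\label{prop:rel}
Let $k\ge1$, and let $(x,\ell)$ range over a bounded subset of $\CC^N\times\CC$ on which $\chi_1,\dots,\chi_k$ are bounded. For $0\le j\le k$,
\begin{align}
z_{k-1,j}-z_{kj}&=\delta\Phi_{kj}+\sum_{i,l\le k-1}c^{kj}_{il}z_{il}+\err,\label{eq:relz}\\
H(m^{k-1})-H(m^k)-\int_{q_k}^{q_{k-1}}(1-r)\xi''(r)\,dr&=\delta\Psi_k+\sum_{i,l\le k}c^k_{il}z_{il}+\err,\label{eq:relH}\\
\tau(J_k^TJ_k)&=\prod_{i=1}^k\chi_i^2\,\xi''(q_{i-1})+O\big(\max_{i,l<k}|z_{il}|\big)+o(1),\label{eq:relJ}
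\end{align}
where $\err=o(1)+O(|\ell-\lambda(x)|)$. The tree fields $\Phi_{kj},\Psi_k$ and the scalars $c^{kj}_{il},c^k_{il}$ are polynomials in $x,\chi_1,\dots,\chi_k$, bounded with all their derivatives. After multiplication by $a_k$ if $j<k$, and by $a_k^2$ if $j=k$, \eqref{eq:relz} needs only the boundedness of $\chi_1,\dots,\chi_{k-1}$.
\end{proposition}
The proof is in Appendix~\ref{app:rel}.

\subsection{Stationary configurations}

Consider a sequence of sizes $N\to\infty$, disorders in $\mathcal G_N$ and points $x_N\in S$. We call it {\it stationary} if $\delta\Phi(x_N)\to0$ for every tree field $\Phi$ and $\lambda(x_N)$ has a limit.

\begin{proposition}\label{prop:stat}
For a stationary sequence, run \eqref{eq:amp} with $\ell=\lim\lambda(x_N)$. Then $a_k\ge1$ for all $k$, all the $z_{ij}(x_N)$ tend to zero, and
\begin{equation}\label{eq:statH}
H(x_N)-H(m^k(x_N))\to\int_{q_k}^1(1-r)\xi''(r)\,dr .
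\end{equation}
The numbers $q_k$ decrease to a limit $q\in[0,1)$, and
\begin{equation}\label{eq:star}
\ell-\lambda^*=\frac q{1-q}-\xi'(q).
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $a_1,\dots,a_{k-1}\ge1$ and that $z_{il}\to0$ for $i,l\le k-1$. The multiplied form of \eqref{eq:relz} gives $h^{k-1}\cdot m^j\to a_k-1$ for $j<k$, and then $|h^{k-1}|^2\to a_k(a_k-1)$. Since $|m^0|=1$, Cauchy--Schwarz gives $(a_k-1)^2\le a_k(a_k-1)$, that is, $a_k\ge1$. Dividing by $a_k$ and $a_k^2$ shows that $z_{kj}\to0$ for $j\le k$, which completes the induction. Summing \eqref{eq:relH} gives \eqref{eq:statH}. Finally $0\le q_k\le1$, $q_1<q_0$ and $\xi'$ is increasing on $[0,1]$, so $q_k$ decreases, and \eqref{eq:star} is the fixed-point equation of \eqref{eq:amp}.
\end{proof}

The following reading of \eqref{eq:star} is heuristic and is not used in the proofs. A stationary configuration belongs to a state with magnetization $\lim_km^k$ and self-overlap $q$. Condition \eqref{NS} says precisely that every state with $q>0$ has $\ell>\lambda^*$. This is why all the traps lie in $A$.

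\section{Trial functions below the dynamical temperature}\label{sec:upper}

When \eqref{NS} fails, the coordinates of $m^k$ are slow observables.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $\ell=\lambda^*$, so that $q_{k+1}=\xi'(q_k)/(1+\xi'(q_k))$. If \eqref{NS} fails at $\bar q\in(0,1)$, the decreasing sequence $q_k$ stays above $\bar q$, and $\Delta_k\to0$. By Lemmas~\ref{lem:eq} and~\ref{lem:square}(2) and by \eqref{eq:div}, $\lambda-\lambda^*$ and every $\delta\Phi$ tend to zero in $\mu$-measure. By \eqref{eq:relz} so does every $z_{ij}$.

{\it Dirichlet energy.} Since $\kappa_i\ge\xi''(q_i)$, $\Delta_1=\chi_1$ and $\chi_k\le1$, \eqref{eq:scalar} gives
\[
\prod_{i=1}^k\chi_i^2\xi''(q_{i-1})=\chi_1\chi_k\,\xi''(1)\prod_{i=1}^{k-1}\chi_i\chi_{i+1}\xi''(q_i)\le\xi''(1)\,\Delta_k .
\]
By \eqref{eq:relJ}, $\sum_{i=1}^N\cE(m^k_i)\le\xi''(1)\Delta_k+o(1)$.

{\it Mean.} Gaussian integration by parts gives $\E\mu(H)=\xi(1)-\E\,\mu^{\otimes2}(\xi(x\cdot x'))$. The left side tends to $\xi(1)$, by Lemma~\ref{lem:eq} and because $\sup_S|H|$ is bounded in $L^2$. Moreover $\mu^{\otimes2}((x\cdot x')^p)=|\mu(x^{\otimes p})|^2\ge0$, so $\mu^{\otimes2}(\xi(x\cdot x'))\to0$ in probability. If \eqref{eq:wp} holds, its application to linear functions shows that $x\cdot x'$ has variance $O(1/N)$ around $|\mu(x)|^2$. On that event, therefore, $|\mu(x)|\to0$ in probability.

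Summing \eqref{eq:wp} over the coordinates of $m^k$ and using Cauchy--Schwarz, we find
\[
\bar q\le q_k=\mu(x\cdot m^k)+o(1)\le\big(C\xi''(1)\Delta_k\big)^{1/2}+o(1).
\]
This is false for a large fixed $k$.
\end{proof}

\section{A Bochner criterion with vector fields}\label{sec:lower}

\subsection{The criterion}

We use Bochner's formula through the Bakry--\'Emery theorem \cite[Sec.~5.7]{BGL}: if $\pi\propto e^{U}\sigma$ and $\mathrm{Ric}-\nabla_S^2U\ge\rho>0$, then $\Ent_\pi(f^2)\le(2/\rho)\int|\nabla_Sf|^2d\pi$. On $S$ one has $\mathrm{Ric}=N-2$. In the criterion below, the curvature of $\mu$ has to be positive only on a set $G$, and only after a change of coordinates. Outside $G$ a vector field takes over.

\begin{proposition}\label{prop:crit}
Let $\Lambda,\theta,c_1>0$ and $n$ be fixed, and let $\mu(A)\le e^{-c_1N}$. Suppose that an open set $G\subset S$ has the following two properties.
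\begin{enumerate}[label=\textup{(\alph*)}]
\item There are a smooth function $F$ vanishing on $G$, with $|F|,|\nabla_SF|\le\Lambda$, and a diffeomorphism $T$ of $S$ with $\Lambda$-Lipschitz inverse, which maps the probability measure $\hat\mu\propto e^{-NF}\mu$ to a measure proportional to $e^{NR}\sigma$ with $\nabla_S^2R\le1/4$.
\item There are fields $Y_1,\dots,Y_n$ as in Lemma~\ref{lem:square} such that $\max_i|N^{-1}\dv_\mu Y_i|\ge\theta$ on $S\setminus(A\cup G)$.
\end{enumerate}
Then \eqref{eq:lsi} holds for $N$ large, with constants depending only on $\Lambda,\theta,c_1,n$.
\end{proposition}
\begin{proof}
By density it suffices to treat probability measures $d\nu=f^2d\mu$ with $f$ smooth and positive. By (b) and Lemma~\ref{lem:square}(2)--(3),
\begin{equation}\label{eq:outside}
\mu(G^c)\le e^{-cN},\qquad N\nu(G^c)\le N\nu(A)+C\,\cI(\nu)+C\,\KL(\nu)/N+e^{-cN}.
\end{equation}
The Bakry--\'Emery theorem applies to $e^{NR}\sigma$ with $\rho=N/2$. Transporting it by $T^{-1}$,
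\[
\int\ln\frac{d\nu}{d\hat\mu}\,d\nu\le\frac{\Lambda^2}N\int\Big|\nabla_S\ln\frac{d\nu}{d\mu}+N\nabla_SF\Big|^2d\nu\le2\Lambda^2\cI(\nu)+2\Lambda^4N\nu(G^c).
\]
Since $\int e^{-NF}d\mu\ge\mu(G)$, we also have $\int\ln(d\hat\mu/d\mu)\,d\nu\le\Lambda N\nu(G^c)-\ln\mu(G)$. The two left sides add up to $\KL(\nu)$. Insert \eqref{eq:outside} and absorb the term $C\,\KL(\nu)/N$.
\end{proof}

\subsection{The route from the iteration to the criterion}

Assume \eqref{NS}. Fix $\alpha_0\in(0,1)$ so small that $\alpha_0\|\nabla_S^2H\|\le1/8$ on $\mathcal G_N$. For $\alpha\in[\alpha_0,1]$ the Hamiltonian $\alpha H$ has mixture $\alpha^2\xi$, which also satisfies \eqref{NS}. Objects built from it carry the subscript $\alpha$. We verify the hypotheses of Proposition~\ref{prop:crit} in four steps.
\begin{enumerate}
\item[Step 1.] Near the equilibrium configurations the iteration contracts to $0$. Away from them, and outside $A$, some divergence is of order one.
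\item[Step 2.] Summing Proposition~\ref{prop:rel} over $k$ writes $H-\xi(1)$ as the divergence of a bounded field, to any accuracy.
\item[Step 3.] The flow of these fields carries $\mu$ close to $\mu_{\alpha_0}$ on a set $G$. This gives (a).
\item[Step 4.] The fields of Step 1, pulled back by the flow, give (b).
\end{enumerate}

\section{From the iteration to the Gibbs measure}\label{sec:steps}

In Steps 1 and 2 all constants are uniform in $\alpha\in[\alpha_0,1]$, and we omit the subscript.

\subsection{Step 1: the region of contraction}

\begin{lemma}\label{lem:contract}
There are $\eps,\eta,C>0$ and an integer $K\ge2$ such that, for complex $\ell$ with $|\ell-\lambda^*|\le\eta$, one has $|\chi_k|\le2$ for all $k$ and $|q_k|\le\eps^2/16$ for $k\ge K-1$. If moreover $x\in\CC^N$, $|x|\le2$ and $|m^{K-1}|,|m^K|\le\eps$, then for all $k\ge1$ and $j\le k$
\begin{equation}\label{eq:geom}
|m^k|+|\Phi_{kj}|+|\Psi_k|+\sum_{i,l}|c^{kj}_{il}|+\sum_{i,l}|c^k_{il}|\ \le\ C\,4^{-k}.
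\end{equation}
\end{lemma}
The proof is in Appendix~\ref{app:contract}. This $\eta$ is the one in \eqref{eq:A}. Where $|\lambda(x)-\lambda^*|\le\eta$, evaluate the iterates at $\ell=\lambda(x)$ and set
\[
\Gamma(x)=\max\Big\{\frac{|\lambda(x)-\lambda^*|}\eta,\ \frac{|m^{K-1}|}\eps,\ \frac{|m^K|}\eps\Big\};
\]
elsewhere set $\Gamma=\infty$. We will use the regions
\[
\mathcal U=\{x\in\CC^N:\ |x|<2,\ \Gamma(x)<1\},\qquad U(t)=\{x\in S:\ \Gamma(x)<t\}.
\]
The maps $\lambda,m^{K-1},m^K$ have bounded derivatives in $x$ and $\alpha$. Hence every point of $U(5/6)$ is the centre of a complex ball of fixed radius inside $\mathcal U$. For the same reason, for fixed $t<t'<1$ there are cutoffs equal to $1$ on $U(t)$ and supported in $U(t')$, with bounded derivatives in $x$ and $\alpha$.

\begin{lemma}\label{lem:rigid}
There are tree fields $\Phi_1,\dots,\Phi_n$ and $\theta>0$, independent of $\alpha$, such that $\max_i|\delta\Phi_i(x)|\ge4\theta$ whenever $x\in S\setminus U(1/2)$ and $\lambda(x)\le\lambda^*+\eta$.
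\end{lemma}
\begin{proof}
The tree fields are spanned by a countable family, the same for all $\alpha$. If the Lemma is false, a diagonal argument gives a sequence with $\alpha_N\to\alpha$ which is stationary for $\alpha H$, with $\ell\le\lambda^*+\eta$ and $x_N\notin U_{\alpha_N}(1/2)$. By \eqref{eq:star} and \eqref{NS}, $\ell\ge\lambda^*$, so Lemma~\ref{lem:contract} applies to $\ell$. By Proposition~\ref{prop:stat}, $|m^k(x_N)|^2\to q_k$, which is at most $\eps^2/16$ for $k=K-1,K$. Then \eqref{eq:geom} gives $q_k\le C^216^{-k}$, so $q=0$, and \eqref{eq:star} gives $\ell=\lambda^*$. Thus $\limsup\Gamma_{\alpha_N}(x_N)\le1/4$, a contradiction.
\end{proof}

\subsection{Step 2: the energy as a divergence}

\begin{proposition}\label{prop:field}
There is $C$ such that, for every $\iota>0$ and $N\ge N(\iota)$, there are a field $V$ and a function $\psi$, holomorphic on $\mathcal U$, real at real points and smooth in $\alpha$, with
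\[
|V|\le C,\qquad |H-\xi(1)-\delta V-\psi\,z_{00}|\le\iota\qquad\text{on }\mathcal U .
\]
\end{proposition}
It is essential that $C$ does not depend on $\iota$.

\begin{proof}
Substitute $\ell=\lambda(x)$ in Proposition~\ref{prop:rel}. This changes the Jacobian of each field by a bounded matrix of rank one, hence its divergence $\delta$ by $O(1/N)$. Write $\simeq$ for equality on $\mathcal U$ up to a holomorphic multiple of $z_{00}$ and an error that tends to zero as $N\to\infty$ at fixed $k$. Define $V_{00}=0$ and, first for $j<k$ and then for $j=k$,
\[
V_{kj}=V_{jk}=V_{k-1,j}-\Phi_{kj}-\sum_{i,l\le k-1}c^{kj}_{il}V_{il}.
\]
By \eqref{eq:relz} and the second identity in \eqref{eq:div}, $z_{kj}\simeq\delta V_{kj}$. Let $v_k=\max_{i,l\le k}\sup_{\mathcal U}|V_{il}|$. By \eqref{eq:geom},
\[
1+v_k\le(1+2C4^{-k})(1+v_{k-1}),
\]
so $v_k$ is bounded independently of $k$. Summing \eqref{eq:relH} and using \eqref{eq:geom} again,
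\[
H(x)-H(m^k)-\int_{q_k}^1(1-r)\xi''(r)\,dr\simeq\delta V_k',\qquad V_k'=\sum_{j=1}^k\Big(\Psi_j+\sum_{i,l\le j}c^j_{il}V_{il}\Big),
\]
with $V_k'$ bounded independently of $k$. Since $\int_0^1(1-r)\xi''(r)\,dr=\xi(1)$, the integral equals $\xi(1)-q_k\,\varpi(q_k)$ for a polynomial $\varpi$. Finally $q_k=x\cdot m^k-z_{0k}$. Therefore
\[
H(x)-\xi(1)\simeq\delta\big(V_k'+\varpi(q_k)V_{0k}\big)+H(m^k)-\varpi(q_k)\,x\cdot m^k .
\]
The last two terms are $O(4^{-k})$. Choose $k$ large, and then $N$.
\end{proof}

\subsection{Step 3: the flow}

In this Step and the next, $C$ does not depend on $\iota$. Let $\varphi_\alpha$ be a cutoff equal to $1$ on $U_\alpha(2/3)$ and supported in $U_\alpha(5/6)$. On $S$ put
\[
W_\alpha=\alpha^{-1}\varphi_\alpha\,PV_\alpha,\qquad r_\alpha=H-\alpha\,\xi(1)+N^{-1}\dv_{\mu_\alpha}W_\alpha .
\]
Cauchy's estimates, which do not depend on the dimension, bound each derivative of $W_\alpha$, and so of $r_\alpha$, by a constant $C$. Applied to the error in Proposition~\ref{prop:field} for $\alpha H$, together with \eqref{eq:div} and $z_{00}|_S=0$, they give
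\begin{equation}\label{eq:rsmall}
\|r_\alpha\|_{C^2(U_\alpha(2/3))}\le C\iota .
\end{equation}
Let $T_\alpha$ solve $\partial_\alpha T_\alpha=W_\alpha\circ T_\alpha$ with $T_1=\mathrm{id}$. By Gronwall's inequality each derivative of $T_\alpha$ and of $T_\alpha^{-1}$ is bounded by a constant $C$.

Let $\tilde\mu_\alpha$ be the image of $\mu_\alpha$ under $T_\alpha^{-1}$. Its density is proportional to $e^{N\alpha H\circ T_\alpha}\det DT_\alpha$. By Liouville's formula the logarithmic derivative of this function in $\alpha$ is $(NH+\dv_{\mu_\alpha}W_\alpha)\circ T_\alpha$, which differs from $Nr_\alpha\circ T_\alpha$ by a constant. Hence
\begin{equation}\label{eq:pull}
\tilde\mu_\alpha\propto e^{-Nw_\alpha}\mu,\qquad w_\alpha=\int_\alpha^1r_{\alpha'}\circ T_{\alpha'}\,d\alpha' .
\end{equation}
Define the open set
\[
G=\{x\in S:\ T_\alpha x\in U_\alpha(1/2)\ \text{for all }\alpha\in[\alpha_0,1]\}.
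\]
Let $\vartheta_\alpha:S\to[0,1]$ be a cutoff equal to $0$ on $U_\alpha(1/2)$ and to $1$ outside $U_\alpha(2/3)$, and let $\Theta=\int_{\alpha_0}^1\vartheta_\alpha\circ T_\alpha\,d\alpha$. Then $\Theta=0$ on $G$. The integrand is $C$-Lipschitz in $\alpha$, so there is $c_2>0$, independent of $\iota$, such that $\Theta(x)<c_2$ forces $T_\alpha x\in U_\alpha(2/3)$ for all $\alpha$. Let $\zeta$ be a fixed smooth function of $\Theta$, equal to $1$ at $\Theta=0$ and to $0$ for $\Theta\ge c_2/2$. With $w=w_{\alpha_0}$, \eqref{eq:rsmall} gives $\|\zeta w\|_{C^2(S)}\le C\iota$.

Take $F=(1-\zeta)w$ and $T=T_{\alpha_0}$. By \eqref{eq:pull}, $\hat\mu\propto e^{N\zeta w}\tilde\mu_{\alpha_0}$, so $T$ maps $\hat\mu$ to a multiple of $e^{NR}\sigma$ with
\[
R=\alpha_0H+(\zeta w)\circ T^{-1},\qquad \|\nabla_S^2R\|\le\tfrac18+C\iota .
\]
For $\iota$ small this is hypothesis (a).

\subsection{\texorpdfstring{Step 4: the fields outside $G$}{Step 4: the fields outside G}}

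With $\Phi_i$ and $\theta$ from Lemma~\ref{lem:rigid}, let $Y_{\alpha,i}=(DT_\alpha)^{-1}\,(P\Phi_i)\circ T_\alpha$. The weighted divergence is invariant under diffeomorphisms, so \eqref{eq:pull} gives
\begin{equation}\label{eq:pulldiv}
u_{\alpha,i}:=N^{-1}\dv_\mu Y_{\alpha,i}=\big(N^{-1}\dv_{\mu_\alpha}P\Phi_i\big)\circ T_\alpha+\nabla_Sw_\alpha\cdot Y_{\alpha,i}.
\end{equation}
In particular $|Y_{\alpha,i}|$, $|\nabla_Su_{\alpha,i}|$ and $|\partial_\alpha u_{\alpha,i}|$ are at most $C$.

Let $x\notin A\cup G$, and let $\alpha$ be the largest value for which $y=T_\alpha x\notin U_\alpha(1/2)$. If $\alpha=1$, then $y=x\notin A$. If $\alpha<1$, then $\Gamma_\alpha(y)=1/2$ by continuity. In both cases $\lambda_\alpha(y)\le\lambda_\alpha^*+\eta$, and Lemma~\ref{lem:rigid} gives an $i$ with $|\delta_\alpha\Phi_i(y)|\ge4\theta$. For $\alpha'>\alpha$ the trajectory lies in $U_{\alpha'}(1/2)$, so $|\nabla_Sw_\alpha(x)|\le C\iota$ by \eqref{eq:rsmall}. For $\iota$ small and $N$ large, \eqref{eq:div} and \eqref{eq:pulldiv} give $|u_{\alpha,i}(x)|\ge2\theta$. Replacing $\alpha$ by the nearest point of a fixed finite grid leaves $|u_{\alpha,i}(x)|\ge\theta$. This is hypothesis (b).

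\section{Completion of the proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
Lemma~\ref{lem:eq} bounds $\mu(A)$. Fix $\iota$ as required in Steps 3 and 4, and apply Proposition~\ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
For $f\ge0$, Jensen's inequality gives
\[
\Ent_\mu(f^2)\ge\mu(f^2)\ln\frac{\mu(f^2)}{\mu(f)^2}\ge\Var_\mu f .
\]
So \eqref{eq:lsi}, applied to $f+\|f\|_\infty$, gives \eqref{eq:wp}. For the first Dirichlet eigenvalue, use a ramp in $\lambda(x)$ between the levels $\lambda^*+\eta/2$ and $\lambda^*+3\eta/4$, and Lemma~\ref{lem:eq}.

Among the positive and negative parts of the first two Dirichlet eigenfunctions there are two non-zero functions with essentially disjoint supports. Their Rayleigh quotients are at most the second eigenvalue. One of them, $f$, has $\mu(f>0)\le1/2$, so $\Ent_\mu(f^2)\ge\mu(f^2)\ln2$. It vanishes on $A$, and \eqref{eq:lsi} gives $\cE(f)\ge c\,\mu(f^2)$.
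\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}(i)]
If the Bakry--\'Emery curvature of a diffusion is at least $-K_0$, then $\KL(\nu_1)\le C(K_0)W_2^2(\nu_0,\mu)$ \cite{BoGL}. On the sphere of radius $\sqrt N$ we have $K_0=O(1)$, so $\KL(\nu_1)\le CN$ for every initial law. By \eqref{eq:lsi},
\begin{equation}\label{eq:ode}
\KL(\nu_t)\le-C\frac d{dt}\KL(\nu_t)+CN\nu_t(A)+e^{-cN},
\end{equation}
and therefore $\KL(\nu_t)\le CNe^{-t/C}+N\int_1^t\nu_{t'}(A)\,dt'+e^{-cN}$. Since $\KL(\nu_t)$ is non-increasing, it suffices that $\int_1^N\nu_t(A)\,dt$ be exponentially small. If $d\nu_0/d\mu\le e^{cN/2}$, then $\nu_t(A)\le e^{cN/2}\mu(A)\le e^{-cN/2}$. For point masses, the $\mu$-average of the integral over the starting point is at most $N\mu(A)$, and Markov's inequality applies.
\end{proof}

For part (ii) we use the algorithmic threshold of Huang and Sellke, proved in \cite{HS1} for even $p$ and in \cite{HS2} in general. For the pure model it states the following. Let $E_{\rm alg}=2\beta\sqrt{(p-1)/p}$ and fix $L,\theta>0$. Then, uniformly over the $LN^{-1/2}$-Lipschitz maps $\mathcal A$ from the couplings $g$ to the unit ball of $\R^N$,
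\begin{equation}\label{eq:alg}
\mathbb P\big(H(\mathcal A(g))\ge E_{\rm alg}+\theta\big)\to0 .
\end{equation}
Lipschitz dependence on the couplings was used to constrain the Langevin dynamics in \cite{HS1,Sel,HS3}. We apply it to the dynamics followed by the iteration \eqref{eq:amp}.

\begin{proof}[Proof of Theorem~\ref{thm:mix}(ii)]
By rotation invariance and convexity it suffices to treat a deterministic starting point.

{\it The traps lie beyond the threshold.} Take a stationary sequence in $A$. Then $\ell>\lambda^*$, so $q>0$ in \eqref{eq:star}. Since $pH(x)=\lambda(x)-1$, equations \eqref{eq:statH} and \eqref{eq:star} give
\[
\lim_{k\to\infty}\lim_{N\to\infty}H(m^k)=\frac qp\Big[\frac1{1-q}+(1-q)\xi''(q)\Big]
=q^{p/2}E_{\rm alg}\,\frac{\varrho+\varrho^{-1}}2,\qquad \varrho=(1-q)\sqrt{\xi''(q)}.
\]
By \eqref{SL}, $\varrho<1$. So for $k$ large and $q'$ slightly larger than $q_k$, the tree field $\Phi=m^k/\sqrt{q'}$ has $\limsup|\Phi(x_N)|<1$ and $\liminf H(\Phi(x_N))>E_{\rm alg}$. The same is true of a nearby tree field with rational coefficients, and these form a countable family. The diagonal argument of Lemma~\ref{lem:rigid} now gives tree fields $\Phi_1,\dots,\Phi_n$ and $\theta>0$ such that every $x\in A$ satisfies, for some $i$,
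\begin{equation}\label{eq:dich}
|\delta\Phi_i(x)|\ge\theta\qquad\text{or}\qquad |\Phi_i(x)|\le1\ \text{ and }\ H(\Phi_i(x))\ge E_{\rm alg}+2\theta .
\end{equation}

{\it The second alternative is not reached.} With $B$ a Brownian motion in $\R^N$, the dynamics is
\[
dx_t=\big(-s(x_t)+x_t/N\big)dt+\sqrt{2/N}\,\big(dB_t-x_t\,(x_t\cdot dB_t)\big).
\]
Let $\Pi$ be the projection on the unit ball, and let $dy_t=-s(\Pi y_t)\,dt+\sqrt{2/N}\,dB_t$, $y_0=x_0$. On $\mathcal G_N$ the maps $s\circ\Pi$ and $\Phi_i\circ\Pi$ are $C$-Lipschitz in $x$ and $CN^{-1/2}$-Lipschitz in $g$. Fix $t$. The inequalities of Doob and Gronwall give $|x_t-y_t|\to0$ in probability. They also show that, for every path $B$, the map $g\mapsto\Phi_i(\Pi y_t)$ is $C_tN^{-1/2}$-Lipschitz on $\mathcal G_N$. Extend it by Kirszbraun's theorem, compose with $\Pi$, and apply \eqref{eq:alg} conditionally on $B$. It follows that $x_t$ satisfies the second alternative in \eqref{eq:dich} with probability $o(1)$.

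{\it The entropy becomes subextensive.} Since $\int_1^\infty\cI(\nu_t)\,dt\le CN$, Lemma~\ref{lem:square}(1) and \eqref{eq:div} bound the time spent in the first alternative. Hence there is $C$ such that, for every fixed $t_1>1$,
\begin{equation}\label{eq:time}
\limsup_{N\to\infty}\ \E\int_1^{t_1}\nu_t(A)\,dt\le C .
\end{equation}
Integrating \eqref{eq:ode} and using monotonicity, with probability tending to one
\[
(t_1-1)\,\KL(\nu_{t_1})/N\le C+C\int_1^{t_1}\nu_t(A)\,dt+o(1).
\]
As $t_1$ is arbitrary, $\nu=\nu_{\ln N}$ satisfies $\KL(\nu)/N\to0$ in probability.

{\it Conclusion.} Let $c$ be the constant of part (i). We have $\nu(\ln(d\nu/d\mu)>cN/2)\le2(\KL(\nu)+1)/(cN)\to0$. Conditioning $\nu$ on the complementary event gives a law at total variation distance $o(1)$ from $\nu$, with density at most $e^{cN}$. Apply part (i) to this law, and then Pinsker's inequality.
\end{proof}

\begin{remark}[the remaining interval]\label{rem:left}
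Purity and \eqref{SL} were used only to obtain \eqref{eq:time}, and a bound $o(t_1)$ in place of $C$ would be enough. So for every $\xi$ satisfying \eqref{NS}, mixing from a random configuration follows if the Lagrange multiplier of the limiting dynamics \cite{CK,BDG} is eventually below $\lambda^*+\eta/2$. We could not prove this. For the pure model the obstruction is the existence, for $\beta_{\rm SL}\le\beta<\beta_d$, of marginal solutions with $\varrho=1$, which \eqref{eq:alg} does not exclude.
\end{remark}

\section*{Concluding summary}

Above the dynamical temperature, all the slow dynamics of a spherical spin glass with interactions of degree at least three comes from the exponentially rare set $A$. Apart from $A$ the Gibbs measure satisfies a logarithmic Sobolev inequality with a constant of order one, and the dynamics mixes in time $O(\ln N)$ from typical and from warm starts. At $T_d$, and below it throughout the replica symmetric phase, even the weak Poincar\'e inequality \eqref{eq:wp} fails. One recursion decides both statements. If $q_k\to0$, the iteration produces the vector fields that complete the Bochner argument; if not, it produces the slow observables.

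We leave open the random start for $\beta_{\rm SL}\le\beta<\beta_d$ and for mixed models. We also do not treat a quadratic interaction or an external field, for which the estimate of Appendix~\ref{app:contract} would have to be replaced.

\appendix

\section{Uniform traces (Lemma~\ref{lem:trace})}\label{app:trace}

\begin{proof}
Let $\mathcal K$ be the set of couplings with $\max_p\|D^pH_p\|\le C_0$. On fixed unit vectors $D^pH_p$ is Gaussian with variance $O(1/N)$. A union bound over a net therefore gives $\mathbb P(\mathcal K)\ge1-e^{-N}$ for $C_0$ large.

Fix real $y_1,\dots,y_n$ in the unit ball, and let $f(g)$ be the left side of \eqref{eq:wick}. Compress the Hessians to the orthogonal complement of an $n$-dimensional space containing the $y_i$. On $\mathcal K$ this changes $f$ by $O(1/N)$. The compressions are jointly Gaussian GOE matrices whose off-diagonal entries have covariances $\xi''(y_i\cdot y_j)/N$. They are thus linear combinations, with bounded coefficients, of $n$ independent GOE matrices. By asymptotic freeness \cite[Theorem~5.4.2]{AGZ}, $f$ differs from the sum in \eqref{eq:wick} by $o(1)$ in probability, at a rate independent of the $y_i$.

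Now $\|\nabla^2H(y)\|_{\rm HS}\le CN^{-1/2}|g|$ and $|\tau(MM')|\le N^{-1/2}\|M\|_{\rm HS}\|M'\|$. So $f$ is $C_n/N$-Lipschitz on $\mathcal K$. Extend it with the same constant. The median of the extension is within $o(1)$ of the sum, and by Gaussian concentration a deviation $\theta$ has probability at most $2e^{-c_n\theta^2N^2}$. This allows a union bound over a $\theta$-net of the $y_i$, which has at most $(3/\theta)^{nN}$ points. On $\mathcal K$ both sides of \eqref{eq:wick} are $C_n$-Lipschitz in the $y_i$. The supremum of the error therefore tends to zero in probability, and a diagonal choice in $n$ defines $\mathcal G_N\subset\mathcal K$.

The error is a polynomial of bounded degree in the $y_i$. By polarization, its supremum over real unit vectors of the ball controls it and its derivatives on complex balls, with constants independent of $N$.
\end{proof}

\section{The relations (Proposition~\ref{prop:rel})}\label{app:rel}

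\begin{proof}
{\it The fields.} For $k\ge1$ put
\[
d_k=m^{k-1}-m^k,\qquad y^k_t=m^k+t\,d_k,\qquad \bar M_k=\int_0^1\nabla^2H(y^k_t)\,dt,
\]
and let $M_k=\nabla^2H(m^k)$ for $k\ge0$. Starting from $J_0=I$, $B_0=0$ and $B_1=\chi_1I$, the Jacobians obey the first of the following recursions, and the second defines the matrices $B_k$:
\begin{equation}\label{eq:JB}
\begin{aligned}
J_{k+1}&=\chi_{k+1}\big[M_kJ_k-\chi_k\xi''(q_k)J_{k-1}\big],\\
B_{k+1}&=\chi_{k+1}\big[B_k\bar M_k+\kappa_k(\Delta_kB_k-\chi_{k-1}B_{k-1})\big].
\end{aligned}
\end{equation}
Set
\[
\Phi_{kj}=B_km^j,\qquad \Psi_k=B_k\Xi_k,\qquad \Xi_k=\int_0^1\nabla H(y^k_t)\,dt .
\]
For a matrix field $B$ define the vector $B^\sharp$ by $B^\sharp\cdot v=\delta(Bv)$ for constant $v$. The product rule gives $I^\sharp=s$ and
\begin{equation}\label{eq:sharp}
B^\sharp\cdot\Phi=\delta(B\Phi)+\tau(B\,D\Phi),\qquad (B_k\bar M_k)^\sharp=\bar M_kB_k^\sharp-L_k,
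\end{equation}
where
\[
L_k\cdot v=\int_0^1\tau\Big(B_k\,\nabla^3H(y^k_t)[v]\,\big((1-t)J_k+tJ_{k-1}\big)\Big)dt .
\]

{\it Reference values of the traces.} The matrices $J_k$ and $B_k$ are linear combinations of words in the letters $M_i,\bar M_i$. By Lemma~\ref{lem:trace}, the trace of a word is, up to $o(1)$, a polynomial in the variables $Q_{ij}=m^i\cdot m^j$. Likewise $L_k$ is, up to $o(1)$, a combination of $m^0,\dots,m^{k-1}$ whose coefficients are polynomials in the $Q_{ij}$, $i,j\le k$. We call {\it reference value} the value of such a polynomial at $Q_{ij}=q_{\max(i,j)}$.

Sums over non-crossing pairings are computed in the full Fock space \cite{NS}. Give the span of the letters the symmetric bilinear form $\langle\nabla^2H(y),\nabla^2H(y')\rangle=\xi''(y\cdot y')$, evaluated at the reference point; positivity is not needed. Extend the form to the tensor algebra, with unit vector $\Omega$ in degree $0$. A letter $e$ acts by $e\,\Omega=e$ and
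\[
e\,(e_1\otimes e_2\otimes\cdots)=e\otimes e_1\otimes e_2\otimes\cdots+\langle e,e_1\rangle\,e_2\otimes\cdots .
\]
These operators are symmetric, and the reference value of the trace of a word $W$ is $\langle\Omega,W\Omega\rangle$. At the reference point $y^k_t\cdot m^i=q_k+t\Delta_k$ for $i<k$. Hence
\[
\langle M_k,M_{k-1}\rangle=\xi''(q_k),\qquad \langle\bar M_k,M_i\rangle=\langle\bar M_k,\bar M_i\rangle=\kappa_k\quad(i<k).
\]
Put $\mathsf j_k=J_k\Omega$, $\mathsf b_k=B_k^T\Omega$ and $\mathsf s_k=\mathsf b_1+\dots+\mathsf b_k$. We claim that
\begin{equation}\label{eq:fock}
\mathsf j_k=\chi_k\,M_{k-1}\otimes\mathsf j_{k-1},\qquad \mathsf s_k=\chi_k\Big(\Omega+\sum_{1\le i<k}\bar M_i\otimes\mathsf b_i\Big).
\end{equation}
Both hold for $k=1$. The first propagates because the contraction in $M_k\,\mathsf j_k$ cancels the second term of \eqref{eq:JB}. If the second holds up to $k$, then $\bar M_k\mathsf b_k=\bar M_k\otimes\mathsf b_k+\kappa_k(\chi_k\mathsf s_{k-1}-\chi_{k-1}\mathsf s_{k-2})$, so \eqref{eq:JB} gives
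\[
\mathsf b_{k+1}=\chi_{k+1}\big(\bar M_k\otimes\mathsf b_k+\kappa_k\Delta_k\,\mathsf s_k\big).
\]
By \eqref{eq:scalar}, $\mathsf s_{k+1}=\chi_{k+1}(\bar M_k\otimes\mathsf b_k+a_k\mathsf s_k)$, which is the claim for $k+1$.

The first formula in \eqref{eq:fock} gives \eqref{eq:relJ}. Next,
\begin{equation}\label{eq:bj}
\langle\mathsf b_k,\mathsf j_j\rangle=\Delta_k\,\mathbf 1_{j<k}.
\end{equation}
For $j=0$ this follows from $\langle\mathsf s_k,\Omega\rangle=\chi_k$. If it holds for $j-1$, then \eqref{eq:fock} gives $\langle\mathsf s_k,\mathsf j_j\rangle=\chi_k\chi_j\sum_{j\le i<k}\kappa_i\Delta_i$. This vanishes for $k\le j$, and by \eqref{eq:scalar} it equals $\chi_k-\chi_j$ for $k\ge j$. Taking differences in $k$ proves \eqref{eq:bj}.

Since $\mathsf b_k$ has degree at most $k-1$, it follows that for any letter $e$
\[
\langle\mathsf b_k,e\,\mathsf j_j\rangle=\chi_j\Delta_k\,\langle e,M_{j-1}\rangle,\qquad j\in\{k-1,k\}.
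\]
With $e=\nabla^2H(y^k_t)$, the reference value of $\tau(B_k\,D\Xi_k)$ is
\begin{equation}\label{eq:refH}
\Delta_k\int_0^1\big((1-t)\chi_k+t\chi_{k-1}\big)\,\xi''(q_k+t\Delta_k)\,dt=\int_{q_k}^{q_{k-1}}(1-r)\xi''(r)\,dr .
\end{equation}
With $e=\nabla^3H(y^k_t)[v]$ we have $\langle e,M_{j-1}\rangle=\xi'''(q_k+t\Delta_k)\,v\cdot m^{j-1}$. After an integration by parts in $t$, the reference value of $L_k$ is
\[
L_k^0=\chi_k\big(\kappa_k-\xi''(q_k)\big)m^{k-1}+\chi_{k-1}\big(\xi''(q_{k-1})-\kappa_k\big)m^{k-2}.
\]

{\it The increments.} Since $\bar M_kd_k=\nabla H(m^{k-1})-\nabla H(m^k)$,
\[
\bar M_kd_k-L_k^0=h^{k-1}-h^k-\kappa_k\big(\chi_km^{k-1}-\chi_{k-1}m^{k-2}\big).
\]
Add $\kappa_k(\Delta_kd_k-\chi_{k-1}d_{k-1})=\kappa_k(\chi_km^{k-1}-\chi_{k-1}m^{k-2}-\Delta_km^k)$. Because $h^{k-1}=a_km^k$, the sum is $a_{k+1}m^k-h^k$ by \eqref{eq:scalar}. Hence
\[
d_{k+1}=\chi_{k+1}\big[\bar M_kd_k-L_k^0+\kappa_k(\Delta_kd_k-\chi_{k-1}d_{k-1})\big].
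\]
Comparing with \eqref{eq:JB} and \eqref{eq:sharp}, the vectors $\rho_k=d_k-B_k^\sharp$ satisfy $\rho_1=\chi_1(\ell-\lambda(x))\,x$ and
\begin{equation}\label{eq:rho}
\rho_{k+1}=\chi_{k+1}\big[\bar M_k\rho_k+\kappa_k(\Delta_k\rho_k-\chi_{k-1}\rho_{k-1})+L_k-L_k^0\big].
\end{equation}
For a polynomial $f(Q)$, with $Q^0$ the reference point, we always use the decomposition
\begin{equation}\label{eq:taylor}
f(Q)-f(Q^0)=\sum_{i\le l}z_{il}\int_0^1\partial_{il}f(Q^0+tz)\,dt .
\end{equation}
Applied to $L_k-L^0_k$, it turns \eqref{eq:rho} into $\rho_k=\sum_{i,l\le k-1}z_{il}\,\rho_{k,il}+\err$, with polynomial fields $\rho_{k,il}$.

By \eqref{eq:sharp}, $d_k\cdot\Phi=\delta(B_k\Phi)+\tau(B_kD\Phi)+\rho_k\cdot\Phi$ for every field $\Phi$. Take $\Phi=m^j$ with $j\le k$. The trace involves only $Q_{il}$ with $i,l\le k-1$, its reference value is \eqref{eq:bj}, and $d_k\cdot m^j-\Delta_k\mathbf 1_{j<k}=z_{k-1,j}-z_{kj}$. With \eqref{eq:taylor} this proves \eqref{eq:relz}. Take $\Phi=\Xi_k$. Then $d_k\cdot\Xi_k=H(m^{k-1})-H(m^k)$, and \eqref{eq:refH} proves \eqref{eq:relH}.

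Finally, each of $d_k,\Delta_k,B_k,\rho_k,m^k,J_k$ is $\chi_k$ times an expression that does not contain $\chi_k$. Removing these factors gives the multiplied form of \eqref{eq:relz}, with errors that do not involve $\chi_k$. The reference values are rational in $\ell$, so they extend by continuity to the zeros of $a_k$, which are isolated because $a_k\sim\ell$ as $\ell\to\infty$.
\end{proof}

\section{The geometric bounds (Lemma~\ref{lem:contract})}\label{app:contract}

\begin{proof}
We write $C_1$ for constants that depend only on $\xi$. We choose $\eps$ small in terms of them, then $K$, then $\eta$. The constants $C$ and $R\ge2$ may depend on all three. Since every interaction has degree at least three,
\begin{equation}\label{eq:cubic}
|\nabla H(y)|\le C_1\eps|y|,\quad \|\nabla^2H(y)\|\le C_1\eps\quad(|y|\le\eps),\qquad |\xi''(q)|\le C_1|q|\quad(|q|\le1).
\end{equation}

{\it The scalars.} At $\ell=\lambda^*$ we have $q_{k+1}=\xi'(q_k)/(1+\xi'(q_k))$, and \eqref{NS} gives $q_k\downarrow0$. The sequences for $\alpha<1$ lie below the one for $\alpha=1$. Choose $K$ with $q_{K-1}\le\eps^2/32$. By continuity, for $\eta$ small and $|\ell-\lambda^*|\le\eta$ we have $|\chi_k|\le2$ for $k<K$ and $|q_{K-1}|\le\eps^2/16$. As long as $|q_k|\le\eps^2/16$, we have $|q_{k+1}|\le2(\eta+C_1|q_k|^2)\le\eps^2/16$. This proves the first assertion, and also $|\kappa_k|+|\xi''(q_k)|\le C_1\eps^2$ for $k\ge K$.

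We will use the following fact: if non-negative numbers satisfy
\begin{equation}\label{eq:rec}
t_{k+1}\le\tfrac1{40}(t_k+t_{k-1})+C4^{-k}\qquad(k\ge K),
\end{equation}
and $t_k\le C$ for $k\le K$, then $t_k\le C'4^{-k}$ for all $k$.

{\it The iterates.} By \eqref{eq:amp}, \eqref{eq:cubic} and induction, $|m^{k+1}|\le\frac1{40}(|m^k|+|m^{k-1}|)\le\eps$ for $k\ge K$. So $|m^k|\le C4^{-k}$. Put $R_i=\eps$ for $i\ge K-1$ and $R_i=R$ for $i<K-1$, with $R$ so large that $|m^i|\le R_i$. Then $Q$ and $Q^0$ both lie in the polydisc $|Q_{ij}|\le R_iR_j$.

{\it The words.} Give the letters $M_i$ and $\bar M_i$ a deterministic weight that bounds both their operator norm and $2\sqrt{\xi''(2R_{i-1}^2)}$. By \eqref{eq:cubic} we can take the weight $C_1\eps$ for $i\ge K$, and a constant $C$ for $i<K$. The weight of a word is the product of the weights of its letters. For a linear combination $B$ of words, let $\wn B$ be the sum of their weights times the absolute values of their coefficients. Then $\|B\|\le\wn B$. By \eqref{eq:JB}, for $\eps$ small $\wn{J_k}$ and $\wn{B_k}$ satisfy \eqref{eq:rec}, so
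\[
\wn{J_k}+\wn{B_k}\le C4^{-k}.
\]
This bounds $\Phi_{kj}$ and $\Psi_k$.

{\it The coefficients.} For a polynomial $f(Q)$, let $\|f\|$ be obtained by replacing its coefficients by their absolute values and $Q_{ij}$ by $2R_iR_j$. This norm is submultiplicative. Since $n2^{-n}\le1$, on the polydisc we have $\sum_{i\le l}|\partial_{il}f|\le\eps^{-2}\|f\|$. The same bound holds for the sum of the absolute values of the coefficients in \eqref{eq:taylor}.

The pairing of two letters with indices $i,j$ has norm at most $\xi''(2R_{i-1}R_{j-1})$. By Cauchy--Schwarz this is at most a quarter of the product of their weights. A word of length $n$ has at most $2^n$ non-crossing pairings. So the polynomial of $\tau(B)$ has norm at most $\wn B$. Inserting one letter $\nabla^2H(y^k_t)$ or $\nabla^3H(y^k_t)[v]$ costs a factor $C$, because all weights are bounded below. Hence the polynomials of $\tau(B_kJ_j)$ and of $\tau(B_kD\Xi_k)$, and the coefficients of $L_k$ taken together, have norm at most $C4^{-k}$.

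By \eqref{eq:rho}, the numbers $t_k=\sum_{i,l}|\rho_{k,il}|$ then satisfy \eqref{eq:rec}, so $t_k\le C4^{-k}$. The scalars $c^{kj}_{il}$ and $c^k_{il}$ are the coefficients in \eqref{eq:taylor} of the two traces, plus $\rho_{k,il}\cdot m^j$ and $\rho_{k,il}\cdot\Xi_k$ respectively. This proves \eqref{eq:geom}.
\end{proof}

\end{document}
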